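\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sech}{sech}

\title{N\'eel order in the AKLT model \\ at large spin or dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the AKLT antiferromagnet on $\Z^d$, $d\geq 3$, and prove that it has N\'eel ordered ground states whenever the spin exceeds an absolute constant. This covers the original model of Affleck, Kennedy, Lieb, and Tasaki in all large dimensions. The result follows from a long-range order estimate which holds for arbitrary continuous nearest-neighbor interactions and does not use Gaussian domination. The proof uses local ratios resembling those that represent Wilson lines in the high-temperature expansion of the lattice Higgs model, and combines them with an entropy argument and diagonal reflections. The same ratios show that lattice Higgs models with more flavors than colors break their flavor symmetry at large hopping parameter, uniformly in the gauge coupling.
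\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The antiferromagnets of Affleck, Kennedy, Lieb, and Tasaki \cite{aklt} are among the few quantum spin systems whose ground states can be written down. On the chain and on the hexagonal lattice the ground state is disordered and its correlations decay exponentially \cite{aklt,klt}. On Cayley trees of large degree there is N\'eel order instead \cite{aklt,fnw}. It has been expected since \cite{aklt} that N\'eel order also occurs on $\Z^d$ when $d$ is large, and simulations find it already for $d=3$ \cite{psa}. To our knowledge, it has not been proved for any dimension or any value of the spin.

The difficulty is a classical one. The spin correlations of the AKLT model are those of a system of unit vectors with edge weight $(1+s\cdot t)^M$ \cite{aah,klt}. For the weight $e^{\beta s\cdot t}$, long-range order in $d\geq3$ is a theorem of Fr\"ohlich, Simon, and Spencer \cite{fss}. Their method of Gaussian domination has been extended in many directions \cite{fils,az,biskup}, and it underlies recent progress on the Heisenberg antiferromagnet \cite{chadha}. However, it requires the weight to split into a Gaussian factor and a reflection positive remainder, which a polynomial weight does not do. Other approaches to continuous symmetry breaking need an abelian symmetry \cite{fs} or a special quenched disorder \cite{gs}, or were developed for the standard $N$-vector model \cite{balaban}.

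In this paper, we prove long-range order without any assumption on the form of the weight, and deduce N\'eel order for the AKLT model. One step resembles an argument of Forsstr\"om, Lenells, and Viklund \cite{flv}. In the high-temperature representation of the lattice Higgs model, they write a Wilson line as a product of local ratios, one for each of its edges, and obtain from this a perimeter law at all temperatures. We use similar ratios to move observables across edges.

We also return to the lattice Higgs model. With one flavor in the fundamental representation, its Higgs and confinement regimes are connected \cite{os,fradkin}; see \cite{flv,f26} for recent work on the abelian case. With several flavors, simulations show a phase in which the global flavor symmetry is broken \cite{bpv}. We prove that this phase is present at every gauge coupling.

\subsection{Preliminary notation}
We write $e_1,\dots,e_d$ for the unit vectors of $\Z^d$ and $|x|=\sum_i|x_i|$ for $x\in\Z^d$. Edges are unordered pairs $\{x,y\}$ of nearest neighbors. A function of a configuration is \emph{local} if it depends on finitely many spins, and $\mu[F]$ denotes the expectation of $F$ under $\mu$. A measure is \emph{periodic} if it is invariant under $q\Z^d$ for some $q\geq1$. We let $dp$ be the normalized Haar measure on $\T^d=(\R/2\pi\Z)^d$.

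\subsection{The AKLT model}
Fix an integer $M\geq1$, and place a quantum spin $\bS_x$ of size $S=Md$ at each $x\in\Z^d$. For an edge $\{x,y\}$, let $P_{xy}$ be the orthogonal projection onto the subspace where the total spin of $x$ and $y$ exceeds $2S-M$. The AKLT Hamiltonian is $\sum_{\{x,y\}}P_{xy}$. The model of \cite{aklt} is the case $M=1$, and general $M$ was introduced in \cite{aah}. By a \emph{ground state} we mean a state $\omega$ on the algebra of local observables with $\omega(P_{xy})=0$ for every edge.

\subsection{Nearest-neighbor spin systems}\label{sec: nn}
Let $X$ be a compact metric space, let $\lambda$ be a probability measure on $X$ with full support, and let $k\colon X\times X\to[0,\infty)$ be continuous and symmetric. For $\sigma\in X^{\Z^d}$ and a finite set $\Lambda\subset\Z^d$, define
\[
K_\Lambda(\sigma)=\prod_{\{x,y\}\cap\Lambda\neq\emptyset}k(\sigma_x,\sigma_y),\qquad Z_\Lambda(\sigma)=\int K_\Lambda(\sigma)\prod_{x\in\Lambda}\lambda(d\sigma_x).
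\]
A probability measure $\mu$ on $X^{\Z^d}$ is a \emph{Gibbs measure} if, for every finite $\Lambda$, we have $Z_\Lambda>0$ almost surely and the conditional law of $\sigma_\Lambda$ given the other spins is $Z_\Lambda^{-1}K_\Lambda\,d\lambda^\Lambda$. When $X$ is a sphere, $\lambda$ is always the uniform measure.

\subsection{The lattice Higgs model with several flavors}
Let $G$ be a closed subgroup of $U(N_c)$. Let $\mathcal V$ be the space of complex $N_c\times N_f$ matrices, with the real inner product $\langle\phi,\phi'\rangle=\operatorname{Re}\tr\phi^*\phi'$. On the torus $(\Z/L\Z)^d$, with $L\geq4$ even, consider gauge fields $U_{xy}=U_{yx}^{-1}\in G$ and Higgs fields $\phi_x$ in the unit sphere of $\mathcal V$. We let $\mathbb E_{L,\beta,\kappa}$ be the expectation for the probability measure whose density with respect to the Haar and uniform measures is proportional to
\begin{equation}\label{eq: higgs}
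\exp\Bigl(\beta\sum_{p}\operatorname{Re}\tr U_p+\kappa\sum_{\{x,y\}}\langle\phi_x,U_{xy}\phi_y\rangle\Bigr).
\end{equation}
Here $U_p$ is the product of the gauge field around the plaquette $p$. The flavor group $U(N_f)$ acts by right multiplication. Its order parameter is the gauge invariant matrix $Q_x=\phi_x^*\phi_x-N_f^{-1}I$, which has mean zero.

\subsection{Main results}
We begin with the AKLT model.

\begin{theorem}[N\'eel order]\label{thm: aklt}
Let $d\geq3$ and $M\geq1$, suppose that $S=Md\geq3\cdot10^5$, and define $m_0>0$ by
\[
m_0^2=1-\frac{12000\,(8+\log S)}{S}.
\]
Then there is $m>m_0$ such that, for every unit vector $\mathbf n\in\R^3$, the AKLT model has a ground state $\omega$ with
\[
\omega(\bS_x)=(-1)^{|x|}(S+1)\,m\,\mathbf n\qquad\text{for all }x\in\Z^d.
\]
Moreover, it has a ground state $\omega'$ with $\liminf_{|x|\to\infty}(-1)^{|x|}\omega'(\bS_0\cdot\bS_x)\geq(S+1)^2m_0^2$.
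\end{theorem}

\begin{remark}
The theorem applies to $M=1$ when $d$ is large, and to $d=3$ when $M$ is large. Since $|\omega(\bS_x)|\leq S$, the bound on $1-m$ has the correct order in $S$ up to the logarithm. The threshold is far from optimal: we do not reach the spin $3$ model on $\Z^3$, which is ordered according to \cite{psa}. We also do not show that the ground states above are limits of ground states on tori.
\end{remark}

Theorem~\ref{thm: aklt} is deduced from the following general result. It bounds the fluctuation between distant spins by an absolute constant times the fluctuation between neighbors.

\begin{theorem}[Long-range order for general interactions]\label{thm: general}
Let $d\geq3$, let $X$, $\lambda$, and $k$ be as in Section~\ref{sec: nn}, and suppose that $k(s,s)>0$ for some $s$. Then there is a translation invariant Gibbs measure $\mu$ such that
\begin{equation}\label{eq: main}
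\limsup_{|x|\to\infty}\mu\bigl[|f(\sigma_0)-f(\sigma_x)|^2\bigr]\leq6000\,\mu\bigl[|f(\sigma_0)-f(\sigma_{e_1})|^2\bigr]
\end{equation}
for every $N$ and every continuous $f\colon X\to\R^N$, and such that, for every non-empty open $B\subseteq X$,
\begin{equation}\label{eq: energy}
\mu\bigl[\log k(\sigma_0,\sigma_{e_1})\bigr]\geq\frac1d\log\lambda(B)+\inf_{B\times B}\log k.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor: ON}
Let $N\geq2$ and $0<m<1$, and let $g\colon[-1,1]\to[0,1]$ be continuous with $g^{-1}(1)=\{1\}$. There is $c=c(g,N,m)$ such that, if $d\geq3$ and $\beta d\geq c$, then the model on $\mathbb S^{N-1}$ with $k(s,t)=g(s\cdot t)^\beta$ has a translation invariant Gibbs measure with $|\mu[\sigma_0]|>m$.
\end{corollary}

\begin{remark}
The function $g$ need not be smooth, monotone, or positive definite. It may also vanish on an interval, which imposes a hard constraint on neighboring spins.
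\end{remark}

Our last result concerns the model \eqref{eq: higgs}. We write $\mathcal E(p)=2\sum_i(1-\cos p_i)$.

\begin{theorem}[Flavor symmetry breaking]\label{thm: higgs}
Let $d\geq3$, $\beta\geq0$, and $\kappa>0$. Then
\[
\liminf_{L\to\infty}\frac1{L^d}\sum_x\mathbb E_{L,\beta,\kappa}[\tr Q_0Q_x]\geq\frac1{N_c}-\frac1{N_f}-\frac{4N_f^2(\kappa+N_c)}{\kappa^2}\int_{\T^d}\frac{dp}{\mathcal E(p)}.
\]
In particular, if $N_f>N_c$, there is long-range order for all $\kappa$ above a threshold that depends neither on $\beta$ nor on $G$.
\end{theorem}

\subsection{Outline of the proof and comparison with other work}
The proof of Theorem~\ref{thm: aklt} has four steps.

The first step has an analogue in \cite{flv}. There, the edge weight of the $\Z_n$ Higgs model is expanded in characters $\chi_j$ with coefficients $\hat\varphi_\kappa(j)$, and each edge of a Wilson line contributes a ratio $\hat\varphi_\kappa(j+1)/\hat\varphi_\kappa(j)$. The ratios exist because no coefficient vanishes when $\kappa>0$, and they do not involve the rest of the system. To see the analogy, regard the edge weight $k$ as a matrix and let $F$ be multiplication by $\chi_1$. Then
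\begin{equation}\label{eq: ratio}
kF=\widehat Fk,\qquad\text{where}\quad\widehat F=kFk^{-1}\quad\text{and}\quad\widehat F\chi_j=\frac{\hat\varphi_\kappa(j+1)}{\hat\varphi_\kappa(j)}\,\chi_{j+1}.
\end{equation}
The first two identities make sense for any invertible weight and any observable $F$. They allow us to replace an observable at one end of an edge by a local expression at the other end. It follows that a Gibbs measure is determined by its restriction to a slab (Proposition~\ref{prop: slab}). The AKLT weight is not invertible, so we add a small term which plays the role of $\kappa$, and remove it at the end.

The second step produces a translation invariant Gibbs measure which is reflection positive in all diagonal mirrors simultaneously. Tori do not provide this, since such mirrors do not all separate a torus. Instead, we fold a given Gibbs measure along parallel mirrors. Folding does not decrease the entropy, so the result is again a Gibbs measure, and the first step shows that folding changes nothing locally (Proposition~\ref{prop: rp}).

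The third step shows that this positivity alone implies an infrared bound, with a constant that does not depend on the interaction (Proposition~\ref{prop: ir}). This uniformity lets us remove the perturbation, which proves Theorem~\ref{thm: general}. The fourth step passes from Gibbs measures to quantum ground states.

Several ingredients have antecedents.
\begin{enumerate}
\item Entropy was used to obtain Markov properties of equilibrium states by Goldstein, Kuik, and Schlijper \cite{gks}, and the folding argument is in the same spirit.
\item Lemma~\ref{lem: line} is a variant of the consequences of the spectral representation found by Sokal \cite{sokal} and, for diagonal mirrors, by Aizenman and Duminil-Copin \cite{adc}, who derived a sliding-scale infrared bound for Ising and $\varphi^4$ models. Here we iterate it over linearly independent directions, which removes the need for correlation inequalities and for Gaussian domination.
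\item The classical representation in Lemma~\ref{lem: quantum} is that of \cite{aah,klt}.
\item Theorem~\ref{thm: higgs} uses \eqref{eq: ratio} quantitatively, within the scheme of \cite{fss,fils}. The closest earlier infrared bound for a composite gauge invariant field that we know is the one of Borgs and Seiler \cite{bs} for Polyakov loops.
\end{enumerate}

\subsection{Structure of the paper}
Section~\ref{sec: prelim} collects facts about mirrors and entropy. Section~\ref{sec: ratio} contains the local ratio representation, and Section~\ref{sec: rp} uses it to prove reflection positivity. The infrared bound is established in Section~\ref{sec: ir}. Theorem~\ref{thm: general} and Corollary~\ref{cor: ON} are proved in Section~\ref{sec: general}, Theorem~\ref{thm: aklt} in Section~\ref{sec: aklt}, and Theorem~\ref{thm: higgs} in Section~\ref{sec: higgs}.

\section{Preliminaries}\label{sec: prelim}

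\subsection{Mirrors}
A \emph{root} is a vector $\pm e_i\pm e_j$ with $i\neq j$. Let $\alpha$ be a root or one of $e_1,\dots,e_d$. For $t\in\Z$, define the layer $\Pi_t$ and the mirror $\theta_t$ by
\[
\Pi_t=\{x\in\Z^d\colon\alpha\cdot x=t\},\qquad\theta_tx=x-\frac{2(\alpha\cdot x-t)}{\alpha\cdot\alpha}\,\alpha.
\]
The map $\theta_t$ is a graph automorphism of $\Z^d$ which fixes $\Pi_t$ pointwise. It reverses the order of the layers and acts on each of them as a translation. The endpoints of an edge lie in the same layer or in adjacent layers.

We say that $\mu$ is \emph{reflection positive for} $(\alpha,t)$ if it is invariant under $\theta_t$ and
\[
\mu\bigl[\,\overline{F\circ\theta_t}\,F\bigr]\geq0
\]
for every continuous local function $F$ of the spins in $\{x\colon\alpha\cdot x\geq t\}$. This property is preserved under weak limits.

\subsection{Entropy and the variational principle}
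In this subsection, $X$ is finite and $k>0$. We write $\Av$ for the mean of a periodic function on $\Z^d$, and $H_\nu$ for Shannon entropy under $\nu$. For a periodic measure $\nu$, set
\[
h(\nu)=\lim_{n\to\infty}\frac{H_\nu(\sigma_{\Lambda_n})}{|\Lambda_n|},\qquad u(\nu)=\Av_x\,\nu\Bigl[\log\lambda(\sigma_x)+\sum_{i=1}^d\log k(\sigma_x,\sigma_{x+e_i})\Bigr],
\]
where $\Lambda_n=[-n,n]^d\cap\Z^d$. We use the variational principle of Dobrushin, Lanford, and Ruelle. Its periodic form follows from the translation invariant one \cite[Chapter~15]{georgii} by grouping the spins into blocks.

\begin{proposition}\label{prop: vp}
Translation invariant Gibbs measures exist. A periodic measure is a Gibbs measure if and only if it maximizes $h+u$ among all periodic measures.
\end{proposition}

If $\prec$ is a translation invariant total order on $\Z^d$ and $\nu$ is periodic, then
\begin{equation}\label{eq: past}
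h(\nu)=\Av_x\,H_\nu(\sigma_x\mid\sigma_y,\ y\prec x).
\end{equation}
Indeed, the chain rule gives $H_\nu(\sigma_{\Lambda_n})=\sum_{x\in\Lambda_n}H_\nu(\sigma_x\mid\sigma_y,\ y\in\Lambda_n,\ y\prec x)$. By martingale convergence and periodicity, the restriction to $\Lambda_n$ changes a term by an amount which tends to zero with the distance from $x$ to the boundary.

\subsection{Standing assumptions}
From now on $d\geq3$. In Sections~\ref{sec: ratio} and~\ref{sec: rp}, we assume that $X$ is finite and that the symmetric matrix $k$ is invertible and has strictly positive entries.

\section{The local ratio representation}\label{sec: ratio}

The purpose of this section is to prove the following.

\begin{proposition}\label{prop: slab}
Let $1\leq i\leq d$. If two Gibbs measures give the same law to the spins in $\{x\colon0\leq x_i\leq1\}$, then they are equal.
\end{proposition}

The next lemma is the form of \eqref{eq: ratio} that we need. We identify $F\colon X\to\R$ with a diagonal matrix and let $\widehat F=kFk^{-1}$. Given an edge $\{x,y\}$, let $\sigma^s$ be $\sigma$ with the spin at $x$ replaced by $s$, and let
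\[
J(s)=\lambda(s)\prod_{z\sim x,\ z\neq y}k(s,\sigma_z).
\]

\begin{lemma}\label{lem: ratio}
Let $\mu$ be a Gibbs measure, and let $W$ be a local function which does not depend on $\sigma_y$. Then
\begin{equation}\label{eq: transport}
\mu\bigl[F(\sigma_y)W(\sigma)\bigr]=\mu\Bigl[\sum_{s\in X}\widehat F(s,\sigma_x)\,\frac{J(s)}{J(\sigma_x)}\,W(\sigma^s)\Bigr].
\end{equation}
\end{lemma}

\begin{proof}
Given all other spins, $\sigma_x$ equals $s$ with probability $J(s)k(s,\sigma_y)/Z_{\{x\}}$. Since $kF=\widehat Fk$, the conditional expectation of $F(\sigma_y)W(\sigma)$ is
\[
\sum_s\frac{J(s)W(\sigma^s)k(s,\sigma_y)F(\sigma_y)}{Z_{\{x\}}}=\sum_{s'}\frac{J(s')k(s',\sigma_y)}{Z_{\{x\}}}\sum_s\widehat F(s,s')\frac{J(s)}{J(s')}W(\sigma^s).
\]
This is the conditional expectation of the function on the right-hand side of \eqref{eq: transport}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: slab}]
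Suppose that the two measures agree on the spins in a set $A$. Suppose also that $A$ contains $x$ and all neighbors of $x$ except $y$. If $W$ is a local function of $\sigma_A$, then so is the function on the right-hand side of \eqref{eq: transport}. Hence the measures agree on the spins in $A\cup\{y\}$.

Starting from the slab, we can in this way add any finite set of sites $y$ with $y_i=2$, one at a time, by taking $x=y-e_i$. Thus the measures agree on $\{0\leq x_i\leq2\}$. Continuing layer by layer in both directions proves the claim.
\end{proof}

\section{Reflection positivity in the diagonal mirrors}\label{sec: rp}

The main result of this section is the following proposition.

\begin{proposition}\label{prop: rp}
A translation invariant Gibbs measure is reflection positive for $(\alpha,t)$ for every root $\alpha$ and every $t\in\Z$.
\end{proposition}

Its proof rests on a folding construction.

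\begin{lemma}\label{lem: fold}
Let $\mu$ be a Gibbs measure which is invariant under $q\Z^d$. Let $\alpha$ be a root or one of $e_1,\dots,e_d$, and let $\ell$ be a positive multiple of $q$. Then there is a periodic Gibbs measure $\nu$ which is reflection positive for $(\alpha,0)$ and agrees with $\mu$ on the spins in $\{x\colon0\leq\alpha\cdot x\leq\ell\}$.
\end{lemma}

\begin{proof}
Let $\Sigma_j=\{x\colon j\ell\leq\alpha\cdot x\leq(j+1)\ell\}$. Let $\tau\colon\Z^d\to\Sigma_0$ be the map which is the identity on $\Sigma_0$ and satisfies $\tau\circ\theta_{j\ell}=\tau$ for all $j$. On $\Sigma_j$, it is a translation if $j$ is even and a mirror if $j$ is odd. There is a unique measure $\nu$ such that, for every $j$,
\begin{enumerate}
\item[(a)] the law of $(\sigma_x)_{x\in\Sigma_j}$ under $\nu$ is the law of $(\sigma_{\tau x})_{x\in\Sigma_j}$ under $\mu$, and
\item[(b)] the spins on the two sides of $\Pi_{j\ell}$ are conditionally independent given the spins in $\Pi_{j\ell}$.
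\end{enumerate}
To construct it, sample $\Sigma_0$ from $\mu$. Then sample the other slabs successively, each from its conditional law given the layer that it shares with the previous one. This is consistent, since (a) prescribes the same law for that layer from both sides.

By uniqueness, $\nu$ is invariant under all $\theta_{j\ell}$ and under translations by vectors in $q\Z^d$ orthogonal to $\alpha$. These generate a group containing $2\ell\Z^d$, so $\nu$ is periodic. If $F$ depends only on the spins in $\{\alpha\cdot x\geq0\}$, then (b) and the invariance under $\theta_0$ give
\[
\nu\bigl[\,\overline{F\circ\theta_0}\,F\bigr]=\nu\Bigl[\bigl|\nu[F\mid\sigma_{\Pi_0}]\bigr|^2\Bigr]\geq0.
\]
It remains to show that $\nu$ is a Gibbs measure. By Proposition~\ref{prop: vp}, it is enough to prove that $u(\nu)=u(\mu)$ and $h(\nu)\geq h(\mu)$.

We use the following observation. The mean over $\Pi_t$ of a $q\Z^d$-periodic function is $q$-periodic in $t$, because $\alpha\cdot e_i=\pm1$ for some $i$. Hence its mean over any $\ell$ consecutive layers equals its overall mean.

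Every edge lies in some $\Sigma_j$. By (a), the contribution to $u(\nu)$ of a layer, or of the edges between two adjacent layers, equals the contribution to $u(\mu)$ of its image under $\tau$. The observation therefore gives $u(\nu)=u(\mu)$.

Next, let $\prec_\pm$ be the order which compares sites first by $\pm\alpha\cdot x$ and then lexicographically. On $\Sigma_j$, the map $\tau$ carries $\prec_+$ to $\prec_+$ if $j$ is even, and to $\prec_-$ if $j$ is odd. Let $j\ell<\alpha\cdot x\leq(j+1)\ell$. The set $\{y\colon y\prec_+x\}$ contains all of $\Pi_{j\ell}$. Using first (b), and then (a) and the fact that conditioning reduces entropy, we get
\[
H_\nu(\sigma_x\mid\sigma_y,\ y\prec_+x)=H_\nu(\sigma_x\mid\sigma_y,\ y\in\Sigma_j,\ y\prec_+x)\geq H_\mu(\sigma_{\tau x}\mid\sigma_y,\ y\prec_\pm\tau x),
\]
where the sign is $(-1)^j$. As $x$ runs through these $\ell$ layers, $\tau x$ runs through $\ell$ consecutive layers. By the observation and \eqref{eq: past}, the mean of the right-hand side is $h(\mu)$. Applying \eqref{eq: past} to $\nu$, we obtain $h(\nu)\geq h(\mu)$.
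\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: rp}]
We first show that every periodic Gibbs measure is invariant under $2\Z^d$. Apply Lemma~\ref{lem: fold} to it with $\alpha=e_i$. By Proposition~\ref{prop: slab}, the folded measure equals the original one, which is therefore invariant under $\theta_0$. The same holds for its translates, so it is also invariant under $\theta_1$. Finally, $\theta_1\theta_0$ is the translation by $2e_i$.

Now let $\mu$ be a translation invariant Gibbs measure and let $\alpha$ be a root. Let $\nu_\ell$ be the measure given by Lemma~\ref{lem: fold}. By the previous paragraph, $\nu_\ell$ is invariant under $2\Z^d$. If $\Lambda$ is finite and $\ell$ is large, then a translate of $\Lambda$ by an element of $2\Z^d$ lies in $\{0\leq\alpha\cdot x\leq\ell\}$. Hence $\nu_\ell$ and $\mu$ agree on the spins in $\Lambda$. Thus $\nu_\ell\to\mu$ weakly, and $\mu$ is reflection positive for $(\alpha,0)$. Translation invariance gives the claim for all $t$.
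\end{proof}

\section{An infrared bound}\label{sec: ir}

In this section, $\Gamma\colon\Z^d\to\R$ is a positive definite function, so that $\Gamma(x)=\int e^{ip\cdot x}\,\widehat\Gamma(dp)$ for a finite positive measure $\widehat\Gamma$ on $\T^d$. We assume that, for every root $\alpha$, every $t\in\Z$, and every finitely supported complex function $v$ on $\{x\colon\alpha\cdot x\geq t\}$,
\begin{equation}\label{eq: rp2}
\sum_{x,y}\overline{v(x)}\,v(y)\,\Gamma(y-\theta_tx)\geq0.
\end{equation}
Let $a$ and $b$ be the masses of $\widehat\Gamma$ at $0$ and at $\boldsymbol\pi=(\pi,\dots,\pi)$, and let
\[
D=\max_{\alpha\text{ root}}2\bigl(\Gamma(0)-\Gamma(\alpha)\bigr).
\]

\begin{proposition}\label{prop: ir}
We have $\Gamma(x)=a+(-1)^{|x|}b+o(1)$ as $|x|\to\infty$, and
\[
\Gamma(0)-a-b\leq700\,D.
\]
\end{proposition}

We need two lemmas and some notation. For a root $\alpha$, let
\[
\eta_\alpha(dp)=|1-e^{i\alpha\cdot p}|^2\,\widehat\Gamma(dp).
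\]
This measure has total mass at most $D$. If $V\subseteq\R^d$ is spanned by roots, its image $\T_V$ in $\T^d$ is a subtorus, and we let $\cA_V$ denote convolution with the Haar probability measure of $\T_V$. These operators preserve inequalities between measures and satisfy $\cA_V\cA_{V'}=\cA_{V+V'}$. When $V=\R\alpha$, we write $\T_\alpha$ and $\cA_\alpha$.

The first lemma compares $\eta_\alpha$ with its average along the direction $\alpha$.

\begin{lemma}\label{lem: line}
For every root $\alpha$, we have $\eta_\alpha\leq4\cA_\alpha\eta_\alpha$.
\end{lemma}

\begin{proof}
Let $\psi$ be finitely supported in $\Pi_0$, let $\hat\psi(p)=\sum_x\psi(x)e^{ip\cdot x}$, and define
\[
c_n=\int|\hat\psi(p)|^2e^{in\alpha\cdot p}\,\widehat\Gamma(dp)=\sum_{x,y}\overline{\psi(x)}\psi(y)\Gamma(y-x+n\alpha).
\]
For $x\in\Pi_0$, we have $\theta_t(x+j\alpha)=x-(j-t)\alpha$. Applying \eqref{eq: rp2} to $v=\sum_{j\geq0}z_j\psi(\cdot-j\alpha)$, with $t=0$ and with $t=-1$, shows that the matrices $(c_{j+l})_{j,l\geq0}$ and $(c_{j+l+1})_{j,l\geq0}$ are positive semidefinite. The sequence $c_n$ is bounded and $c_{-n}=\overline{c_n}$. By Stieltjes' moment theorem, there is therefore a positive measure $\rho$ on $[0,1]$ with $c_n=\int r^{|n|}\rho(dr)$.

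This means that the image of $|\hat\psi|^2\widehat\Gamma$ under $p\mapsto\xi=\alpha\cdot p$ is $\int P_r\,\rho(dr)$, where $P_r$ is the Poisson measure on the circle and $P_1=\delta_0$. The measure $2(1-\cos\xi)P_r(d\xi)$ has mass $2(1-r)$. It vanishes if $r=1$, and otherwise its density with respect to normalized Haar measure is
\[
\frac{2(1-\cos\xi)(1-r^2)}{(1-r)^2+2r(1-\cos\xi)}\leq\frac{4(1-r)}{1+r}\leq4(1-r).
\]
Hence, for every continuous $g\geq0$ on the circle with mean $\bar g$,
\begin{equation}\label{eq: product}
\int g(\alpha\cdot p)\,|\hat\psi(p)|^2\,d\eta_\alpha\leq2\bar g\int|\hat\psi|^2\,d\eta_\alpha=2\int g(\alpha\cdot p)\,|\hat\psi(p)|^2\,d(\cA_\alpha\eta_\alpha).
\end{equation}
The equality holds because $\hat\psi$ is invariant under $\T_\alpha$.

The functions $|\hat\psi|^2$ are uniformly dense among the non-negative continuous functions on $\T^d/\T_\alpha$. Using partitions of unity, we conclude from \eqref{eq: product} that the image of $\eta_\alpha$ under the homomorphism
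\[
\T^d\to\T^1\times(\T^d/\T_\alpha),\qquad p\mapsto(\alpha\cdot p,\ p+\T_\alpha),
\]
is at most twice the image of $\cA_\alpha\eta_\alpha$. The kernel of this homomorphism is $\{0,\pi\alpha\}$. For a Borel set $E$, let $E'=E\cup(E+\pi\alpha)$. Since $\cA_\alpha\eta_\alpha$ is invariant under translation by $\pi\alpha$, we obtain
\[
\eta_\alpha(E)\leq\eta_\alpha(E')\leq2\cA_\alpha\eta_\alpha(E')\leq4\cA_\alpha\eta_\alpha(E).\qedhere
\]
\end{proof}

The second lemma iterates this estimate until the average is over the whole torus. This is where we use that $d\geq3$.

\begin{lemma}\label{lem: iterate}
For every root $\alpha$, we have $\eta_\alpha\leq4\cdot16^{d-1}D\,dp$.
\end{lemma}

\begin{proof}
We claim that if $V$ is spanned by roots and $\alpha\in V$ is a root, then
\begin{equation}\label{eq: induction}
\cA_V\eta_\alpha\leq16^{d-\dim V}D\,dp.
\end{equation}
The lemma follows from the case $V=\R\alpha$ and Lemma~\ref{lem: line}.

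We prove \eqref{eq: induction} by downward induction on $\dim V$. If $V=\R^d$, the left-hand side is $\eta_\alpha(\T^d)\,dp$, and the claim holds. Assume that $V\neq\R^d$. The roots $\gamma$ with $\gamma\cdot\alpha=1$ span $\R^d$. Indeed, up to a signed permutation of the coordinates we have $\alpha=e_1+e_2$, and these roots are then $e_1\pm e_j$ and $e_2\pm e_j$ for $j\geq3$. So we can choose such a root $\gamma\notin V$. Then $\gamma'=\alpha-\gamma$ is also a root, and $V'=V+\R\gamma$ equals $V+\R\gamma'$.

Since $|1-e^{i\alpha\cdot p}|\leq|1-e^{i\gamma\cdot p}|+|1-e^{i\gamma'\cdot p}|$, Lemma~\ref{lem: line} gives
\[
\eta_\alpha\leq2\eta_\gamma+2\eta_{\gamma'}\leq8\cA_\gamma\eta_\gamma+8\cA_{\gamma'}\eta_{\gamma'}.
\]
Applying $\cA_V$, we get $\cA_V\eta_\alpha\leq8\cA_{V'}\eta_\gamma+8\cA_{V'}\eta_{\gamma'}$. The induction hypothesis for $V'$ now yields \eqref{eq: induction}.
\end{proof}

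\begin{proof}[Proof of Proposition~\ref{prop: ir}]
The only points where $e^{i\alpha\cdot p}=1$ for all roots are $0$ and $\boldsymbol\pi$. By Lemma~\ref{lem: iterate}, the finite measure $\widehat\Gamma$ is absolutely continuous away from these two points. The Riemann--Lebesgue lemma gives the first assertion.

The restriction of $\Gamma$ to $\Z^3\times\{0\}$ satisfies the assumptions of this section with $d=3$. Its constant $D$ is no larger, and by the first assertion it has the same $a$ and $b$. We may therefore assume that $d=3$. The mean of $|1-e^{i\alpha\cdot p}|^2$ over all roots is then $2(1-w(p))$, where
\[
w(p)=\tfrac13(\cos p_1\cos p_2+\cos p_1\cos p_3+\cos p_2\cos p_3).
\]
Watson \cite{watson} computed $\int(1-w)^{-1}dp=1.3446\ldots$ Averaging the bound of Lemma~\ref{lem: iterate} over the roots, we obtain
\[
\Gamma(0)-a-b\leq1024\,D\int\frac{dp}{2(1-w(p))}\leq700\,D.\qedhere
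\]
\end{proof}

\section{Proof of Theorem~\ref{thm: general}}\label{sec: general}

We now return to the general setting of Section~\ref{sec: nn}.

\begin{proof}[Proof of Theorem~\ref{thm: general}]
Choose probability measures $\lambda_n$ with finite supports $X_n\subseteq X$ which converge weakly to $\lambda$. On $X_n\times X_n$, define
\[
k_n(s,t)=k(s,t)+\tfrac1n+\delta_n\mathbf 1(s=t),
\]
where $\delta_n\in(0,1/n)$ is such that the matrix $k_n$ is invertible. This excludes only finitely many values of $\delta_n$. Let $\mu_n$ be a translation invariant Gibbs measure for $(X_n,\lambda_n,k_n)$. Passing to a subsequence, we may assume that $\mu_n$ converges weakly on $X^{\Z^d}$ to a translation invariant measure $\mu$. By Proposition~\ref{prop: rp}, both $\mu_n$ and $\mu$ are reflection positive for every root and every $t$. In particular, they are invariant under permutations of the coordinates.

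\smallskip
\emph{Proof of \eqref{eq: energy}.} We may assume that the right-hand side is finite. We have
\[
h(\mu_n)+\mu_n[\log\lambda_n(\sigma_0)]\leq H_{\mu_n}(\sigma_0)+\mu_n[\log\lambda_n(\sigma_0)]\leq0.
\]
Comparing $\mu_n$ with the product measure with marginals $\lambda_n(\cdot\mid B)$ in Proposition~\ref{prop: vp}, we therefore get
\[
d\,\mu_n[\log k_n(\sigma_0,\sigma_{e_1})]\geq h(\mu_n)+u(\mu_n)\geq\log\lambda_n(B)+d\inf_{B\times B}\log k.
\]
Fix $\delta>0$. For large $n$ we have $k_n\leq k+\delta$, and $\liminf_n\lambda_n(B)\geq\lambda(B)$ since $B$ is open. Hence \eqref{eq: energy} holds with $k+\delta$ in place of $k$ on the left-hand side. Letting $\delta\downarrow0$ proves \eqref{eq: energy}.

\smallskip
\emph{The Gibbs property.} Since $k(s,s)>0$ for some $s$, the right-hand side of \eqref{eq: energy} is finite for some $B$. Thus all edge weights are positive $\mu$-almost surely. As $k$ is continuous and $\lambda$ has full support, it follows that $Z_\Lambda>0$ almost surely.

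For continuous local $F$, the identity
\[
\mu[FZ_\Lambda]=\mu\Bigl[\int FK_\Lambda\,d\lambda^\Lambda\Bigr]
\]
holds for the approximating systems. It passes to the limit, because both integrands converge uniformly. It then extends to all measurable $F\geq0$. Replacing $F$ by $F/Z_\Lambda$ on $\{Z_\Lambda>0\}$ shows that $\mu$ is a Gibbs measure.

\smallskip
\emph{Proof of \eqref{eq: main}.} Let $\Gamma(x)=\mu[f(\sigma_0)\cdot f(\sigma_x)]$ and $\varepsilon=\mu[|f(\sigma_0)-f(\sigma_{e_1})|^2]$. Reflection positivity, applied to the components of $\sum_xv(x)f(\sigma_x)$, gives \eqref{eq: rp2}. The triangle inequality gives $D\leq4\varepsilon$, and
\[
4b\leq\int2(1-\cos p_1)\,\widehat\Gamma(dp)=\varepsilon.
\]
By Proposition~\ref{prop: ir}, the left-hand side of \eqref{eq: main} equals $2(\Gamma(0)-a+b)$, which is at most $1400D+4b\leq5601\varepsilon$. This completes the proof.
\end{proof}

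The following standard lemma turns long-range order into spontaneous magnetization.

\begin{lemma}\label{lem: magnet}
Let $X$ be a sphere and $m\geq0$. Suppose that a translation invariant Gibbs measure $\mu$ satisfies $\liminf_{|x|\to\infty}\mu[\sigma_0\cdot\sigma_x]>m^2$. Then there is a translation invariant Gibbs measure $\mu'$ with $|\mu'[\sigma_0]|>m$.
\end{lemma}

\begin{proof}
By the ergodic theorem, $\bar\sigma=\lim_n|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}\sigma_x$ exists almost surely, and by assumption $\mu[|\bar\sigma|^2]>m^2$. So there is a unit vector $\mathbf n$ for which $E=\{\bar\sigma\cdot\mathbf n>m\}$ has positive probability. The event $E$ is translation invariant and is unaffected by changing finitely many spins. Hence $\mu'=\mu(\cdot\mid E)$ is a translation invariant Gibbs measure, and $\mu'[\sigma_0]\cdot\mathbf n=\mu'[\bar\sigma]\cdot\mathbf n>m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: ON}]
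Let $\mu$ be given by Theorem~\ref{thm: general}, and fix $\delta_1<(1-m^2)/6000$ with $\delta_1>0$. By the assumptions on $g$, there is $C>0$ such that $|s-t|^2\leq\delta_1-C\log g(s\cdot t)$ for all $s,t$. Choose an open cap $B$ such that $-\log g(s\cdot t)\leq\delta_1/(2C)$ on $B\times B$. If $\beta d\geq2C\delta_1^{-1}\log(1/\lambda(B))$, then \eqref{eq: energy} gives $\mu[-\log g(\sigma_0\cdot\sigma_{e_1})]\leq\delta_1/C$. Thus $\mu[|\sigma_0-\sigma_{e_1}|^2]\leq2\delta_1$, and \eqref{eq: main} yields
\[
\liminf_{|x|\to\infty}\mu[\sigma_0\cdot\sigma_x]\geq1-6000\,\delta_1>m^2.
\]
The claim follows from Lemma~\ref{lem: magnet}.
\end{proof}

\section{The AKLT model, and proof of Theorem~\ref{thm: aklt}}\label{sec: aklt}

In this section, $X=\mathbb S^2$ and
\[
k(s,t)=\Bigl(\frac{1+s\cdot t}2\Bigr)^M=\Bigl(1-\frac{|s-t|^2}4\Bigr)^M.
\]
We first attach a quantum ground state to every Gibbs measure of this model.

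\begin{lemma}\label{lem: quantum}
For every Gibbs measure $\mu$, the AKLT model has a ground state $\omega$ such that, for all $x\neq y$,
\begin{equation}\label{eq: quantum}
\omega(\bS_x)=(-1)^{|x|}(S+1)\,\mu[\sigma_x],\qquad\omega(\bS_x\cdot\bS_y)=(-1)^{|x-y|}(S+1)^2\mu[\sigma_x\cdot\sigma_y].
\end{equation}
\end{lemma}

\begin{proof}
Realize the spin $S$ representation as the homogeneous polynomials of degree $2S$ in $(u,v)\in\mathbb S^3\subset\mathbb C^2$. We use the inner product of $L^2(\mathbb S^3)$ and the operators $S^+=u\partial_v$, $S^-=v\partial_u$, and $S^3=\frac12(u\partial_u-v\partial_v)$. Define $\Omega\in\mathbb S^2$ by $\Omega^1+i\Omega^2=2u\bar v$ and $\Omega^3=|u|^2-|v|^2$. This map carries the uniform measure to the uniform measure. Using $\int|u|^{2j}|v|^{2l}=j!\,l!/(j+l+1)!$, one checks on monomials that
\begin{equation}\label{eq: symbol}
\langle\Psi',\bS\Psi\rangle=(S+1)\langle\Psi',\Omega\Psi\rangle
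\end{equation}
for all $\Psi$ and $\Psi'$ in the representation.

Let $\Lambda$ be finite and let $\sigma$ be given outside $\Lambda$. For $y\notin\Lambda$, choose $(u_y,v_y)$ with $\Omega_y=(-1)^{|y|}\sigma_y$, and define
\[
\Psi_\Lambda^\sigma=\prod_{\{x,y\}\cap\Lambda\neq\emptyset}(u_xv_y-v_xu_y)^M,
\]
where the even endpoint of each edge is written first. This polynomial has degree $2dM=2S$ in each $(u_x,v_x)$ with $x\in\Lambda$, so it is a vector for the spins in $\Lambda$. Up to a phase, it depends only on $\sigma$.

If $\{x,y\}\subseteq\Lambda$ is an edge, then $\Psi_\Lambda^\sigma$ is the product of the $SU(2)$ invariant $(u_xv_y-v_xu_y)^M$ and a polynomial of degree $2S-M$ at each of $x$ and $y$. The total spin of $x$ and $y$ is therefore at most $2S-M$, that is, $P_{xy}\Psi_\Lambda^\sigma=0$.

Put $\sigma_x=(-1)^{|x|}\Omega_x$ also for $x\in\Lambda$. Since $|u_xv_y-v_xu_y|^2=(1-\Omega_x\cdot\Omega_y)/2$, we have $|\Psi_\Lambda^\sigma|^2=K_\Lambda(\sigma)$ and $\|\Psi_\Lambda^\sigma\|^2=Z_\Lambda(\sigma)$. Hence
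\[
\omega_\Lambda(A)=\mu\bigl[Z_\Lambda^{-1}\langle\Psi_\Lambda^\sigma,A\Psi_\Lambda^\sigma\rangle\bigr]
\]
is a state on the observables in $\Lambda$, and it vanishes on $P_{xy}$ for all edges in $\Lambda$. By \eqref{eq: symbol} and the Gibbs property, it satisfies \eqref{eq: quantum} for $x,y\in\Lambda$. Any subsequential limit of $\omega_{\Lambda_n}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: aklt}]
Let $\mu$ be given by Theorem~\ref{thm: general}, and let $\varepsilon=\mu[|\sigma_0-\sigma_{e_1}|^2]$. Let $B$ be an open cap with $\lambda(B)=1/S$. Its angular radius $r$ satisfies $\cos r=1-2/S$, and $k\geq(\cos r)^{2M}$ on $B\times B$. Since $\log k(s,t)\leq-M|s-t|^2/4$, the bound \eqref{eq: energy} gives
\[
\frac M4\,\varepsilon\leq\frac{\log S}d-2M\log\Bigl(1-\frac2S\Bigr)<\frac{\log S}d+\frac{8M}S.
\]
As $S=Md$, this says that $\varepsilon<4(8+\log S)/S$. Applying \eqref{eq: main} with $f(s)=s$, we obtain
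\[
\liminf_{|x|\to\infty}\mu[\sigma_0\cdot\sigma_x]\geq1-3000\,\varepsilon>m_0^2.
\]
Lemma~\ref{lem: quantum}, applied to $\mu$, now provides $\omega'$.

By Lemma~\ref{lem: magnet}, there is a translation invariant Gibbs measure $\mu'$ with $m=|\mu'[\sigma_0]|>m_0$. Rotations preserve the set of Gibbs measures, so we may arrange that $\mu'[\sigma_0]=m\mathbf n$. Lemma~\ref{lem: quantum}, applied to $\mu'$, provides $\omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm: higgs}}\label{sec: higgs}

Let $A$ be a traceless Hermitian $N_f\times N_f$ matrix with $\tr A^2=1$. We also write $A$ for the operator $\phi\mapsto\phi A$ on the real vector space $\mathcal V$. This operator is symmetric, commutes with $G$, has norm at most one, and satisfies $\Tr A=0$ and $\Tr A^2=2N_c$. Let
\[
F(\phi)=\langle\phi,A\phi\rangle,\qquad F_x=F(\phi_x)=\tr Q_xA.
\]

Consider the edge weight $k_0(\phi,\phi')=e^{\kappa\langle\phi,\phi'\rangle}$. By \eqref{eq: ratio}, the difference between $F$ at the two ends of an edge corresponds to the operator $(F-\widehat F)k_0=Fk_0-k_0F$ on that edge alone. In the high-temperature expansion $k_0=\sum_j\kappa^j\langle\phi,\phi'\rangle^j/j!$, it changes $j$ by two. Exponentiating this operator leads to the weights
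\[
k_t(\phi,\phi')=(\det\cosh tA)^{-1/2}\exp\Bigl(\kappa\langle\phi,\sech(tA)\phi'\rangle+\frac\kappa2\langle\phi,\tanh(tA)\phi\rangle-\frac\kappa2\langle\phi',\tanh(tA)\phi'\rangle\Bigr).
\]
We take this formula as the definition. A Gaussian integration in an eigenbasis of $A$, using $\Tr A=0$ and $|\phi|=|\phi'|=1$, shows that
\begin{equation}\label{eq: gram}
k_{s-t}(\phi,\phi')=c\int_{\mathcal V}e^{-\kappa|\phi-e^{sA}y|^2}\,e^{-\kappa|\phi'-e^{tA}y|^2}\,dy,
\end{equation}
where $c>0$ depends only on $\kappa$ and $\dim\mathcal V$.

For a real function $h$ on the torus, let $Z(h)$ be the partition function of \eqref{eq: higgs} with the weight of each edge replaced by $k_{h_x-h_y}(\phi_x,U_{xy}\phi_y)$. This expression is gauge invariant and does not depend on the orientation of the edge.

\begin{lemma}\label{lem: domination}
For every $h$ and every $\beta\geq0$, we have $Z(h)\leq Z(0)$.
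\end{lemma}

\begin{proof}
Cut the torus into two halves by a pair of hyperplanes bisecting edges, and let $\vartheta$ be the reflection that exchanges the halves. The crossing edges are pairwise disjoint since $L\geq4$. By gauge invariance, we may therefore set the gauge field on them equal to the identity.

A crossing plaquette then contributes $\exp(\beta\operatorname{Re}\tr U_{xy}U_{\vartheta x,\vartheta y}^*)$, which is a positive definite kernel in $(U_{xy},U_{\vartheta x,\vartheta y})$. By \eqref{eq: gram}, a crossing edge contributes a positive definite kernel in the pairs $(\phi_x,h_x)$ and $(\phi_{\vartheta x},h_{\vartheta x})$. The Cauchy--Schwarz inequality gives
\[
Z(h)^2\leq Z(h^+)Z(h^-),
\]
where $h^\pm$ is the $\vartheta$-invariant function which agrees with $h$ on the corresponding half.

The function $Z$ is continuous and depends only on the differences $h_x-h_y$. It tends to zero when one of them tends to infinity, so it attains its maximum. Among the maximizers, choose $h$ with the fewest edges on which $h_x\neq h_y$. If there were such an edge, we could cut through it. Both $h^+$ and $h^-$ would then be maximizers, and one of them would have fewer such edges. Hence $h$ is constant, and the claim follows.
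\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: higgs}]
\end{proof}

\noindent We write $\mathbb E=\mathbb E_{L,\beta,\kappa}$. As $t\to0$,
\[
\log\frac{k_t(\phi,\phi')}{k_0(\phi,\phi')}=\frac{\kappa t}2\bigl(F(\phi)-F(\phi')\bigr)-\frac{t^2}2\bigl(\kappa\langle\phi,A^2\phi'\rangle+N_c\bigr)+O(t^3).
\]
By Lemma~\ref{lem: domination}, the second derivative of $t\mapsto Z(th)$ at zero is non-positive. Since $|\langle\phi,A^2\phi'\rangle|\leq1$ and $F$ is $G$-invariant, this gives
\[
\mathbb E\Bigl[\Bigl(\sum_{\{x,y\}}(h_x-h_y)(F_x-F_y)\Bigr)^2\Bigr]\leq\frac{4(\kappa+N_c)}{\kappa^2}\sum_{\{x,y\}}(h_x-h_y)^2.
\]
Take $h_x=\cos(p\cdot x)$ and $h_x=\sin(p\cdot x)$, where $p\neq0$ is a momentum of the torus, and add the two inequalities. We obtain
\[
\sum_xe^{ip\cdot x}\,\mathbb E[F_0F_x]\leq\frac{4(\kappa+N_c)}{\kappa^2\,\mathcal E(p)}.
\]
Now let $A$ run through an orthonormal basis of the $N_f^2-1$ dimensional space of traceless Hermitian matrices. The products $F_0F_x$ add up to $\tr Q_0Q_x$. Summing over $p\neq0$ and using Fourier inversion, we get
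\[
\mathbb E[\tr Q_0^2]-\frac1{L^d}\sum_x\mathbb E[\tr Q_0Q_x]\leq\frac{4N_f^2(\kappa+N_c)}{\kappa^2}\cdot\frac1{L^d}\sum_{p\neq0}\frac1{\mathcal E(p)}.
\]
The matrix $\phi_0^*\phi_0$ has trace one and rank at most $N_c$, so $\tr Q_0^2\geq1/N_c-1/N_f$. Since $d\geq3$, the Riemann sum on the right converges to $\int dp/\mathcal E(p)$. This proves Theorem~\ref{thm: higgs}.\qed

\begin{thebibliography}{99}

\bibitem{aklt} Affleck, I., Kennedy, T., Lieb, E. H., Tasaki, H., Valence bond ground states in isotropic quantum antiferromagnets, Commun. Math. Phys. 115 (1988), 477--528.

\bibitem{adc} Aizenman, M., Duminil-Copin, H., Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, Ann. of Math. 194 (2021), 163--235.

\bibitem{az} Angelescu, N., Zagrebnov, V. A., A lattice model of liquid crystals with matrix order parameter, J. Phys. A 15 (1982), L639--L643.

\bibitem{aah} Arovas, D. P., Auerbach, A., Haldane, F. D. M., Extended Heisenberg models of antiferromagnetism: analogies to the fractional quantum Hall effect, Phys. Rev. Lett. 60 (1988), 531--534.

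\bibitem{balaban} Balaban, T., A low temperature expansion for classical $N$-vector models. I. A renormalization group flow, Commun. Math. Phys. 167 (1995), 103--154.

\bibitem{biskup} Biskup, M., Reflection positivity and phase transitions in lattice spin models, Lecture Notes in Math. 1970, Springer (2009), 1--86.

\bibitem{bpv} Bonati, C., Pelissetto, A., Vicari, E., Phase diagram, symmetry breaking, and critical behavior of three-dimensional lattice multiflavor scalar chromodynamics, Phys. Rev. Lett. 123 (2019), 232002.

\bibitem{bs} Borgs, C., Seiler, E., Lattice Yang--Mills theory at nonzero temperature and the confinement problem, Commun. Math. Phys. 91 (1983), 329--380.

\bibitem{chadha} Chadha, N., Wang, T., Nosov, P. A., Scheer, M. G., Khalaf, E., Establishing N\'eel order in the square-lattice antiferromagnetic Heisenberg model: a bootstrap proof, arXiv:2611.03241 (2026).

\bibitem{fnw} Fannes, M., Nachtergaele, B., Werner, R. F., Ground states of VBS models on Cayley trees, J. Stat. Phys. 66 (1992), 939--973.

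\bibitem{f26} Forsstr\"om, M. P., Phase transitions in the charged compact abelian lattice Higgs model, arXiv:2602.21679 (2026).

\bibitem{flv} Forsstr\"om, M. P., Lenells, J., Viklund, F., Wilson lines in the lattice Higgs model at strong coupling, arXiv:2211.03424 (2022).

\bibitem{fradkin} Fradkin, E., Shenker, S. H., Phase diagrams of lattice gauge theories with Higgs fields, Phys. Rev. D 19 (1979), 3682--3697.

\bibitem{fils} Fr\"ohlich, J., Israel, R., Lieb, E. H., Simon, B., Phase transitions and reflection positivity. I, Commun. Math. Phys. 62 (1978), 1--34.

\bibitem{fss} Fr\"ohlich, J., Simon, B., Spencer, T., Infrared bounds, phase transitions and continuous symmetry breaking, Commun. Math. Phys. 50 (1976), 79--95.

\bibitem{fs} Fr\"ohlich, J., Spencer, T., Massless phases and symmetry restoration in abelian gauge theories and spin systems, Commun. Math. Phys. 83 (1982), 411--454.

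\bibitem{gs} Garban, C., Spencer, T., Continuous symmetry breaking along the Nishimori line, J. Math. Phys. 63 (2022), 093302.

\bibitem{georgii} Georgii, H.-O., Gibbs Measures and Phase Transitions, 2nd ed., de Gruyter (2011).

\bibitem{gks} Goldstein, S., Kuik, R., Schlijper, A. G., Entropy and global Markov properties, Commun. Math. Phys. 126 (1990), 469--482.

\bibitem{klt} Kennedy, T., Lieb, E. H., Tasaki, H., A two-dimensional isotropic quantum antiferromagnet with unique disordered ground state, J. Stat. Phys. 53 (1988), 383--415.

\bibitem{os} Osterwalder, K., Seiler, E., Gauge field theories on a lattice, Ann. Physics 110 (1978), 440--471.

\bibitem{psa} Parameswaran, S. A., Sondhi, S. L., Arovas, D. P., Order and disorder in AKLT antiferromagnets in three dimensions, Phys. Rev. B 79 (2009), 024408.

\bibitem{sokal} Sokal, A. D., An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$, Ann. Inst. H. Poincar\'e A 37 (1982), 317--398.

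\bibitem{watson} Watson, G. N., Three triple integrals, Quart. J. Math. Oxford 10 (1939), 266--276.

\end{thebibliography}
\end{document}
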